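\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Ainf}{\mathrm{A}_{\mathrm{inf}}}
\newcommand{\Acris}{\mathrm{A}_{\mathrm{cris}}}
\newcommand{\Bcris}{\mathrm{B}_{\mathrm{cris}}}
\newcommand{\Bdrp}{\mathrm{B}_{\mathrm{dR}}^+}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ett}{\textup{\'et}}
\newcommand{\txi}{\widetilde{\xi}}
\newcommand{\isom}{\xrightarrow{\ \sim\ }}
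\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{mainrmk}[mainthm]{Remark}
\numberwithin{equation}{section}

\title[$\Ainf$-cohomology for arbitrary reduction]{$\Ainf$-cohomology and its crystalline comparison:\\ the case of arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach an $\Ainf$-cohomology to every smooth proper rigid space, with no hypothesis on its reduction, and prove that its cohomology groups are Breuil--Kisin--Fargues modules in the sense of almost mathematics. The main step is that the analytic cohomology of $\mO^+$, and of the sheaves of integral differential forms, is almost finitely presented.
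\end{abstract}
\maketitle

\section{Introduction}

Integral $p$-adic Hodge theory, in the form given to it in \cite{BMS}, starts from a formal model with mild singularities. In dimension at least two it is not known that a smooth proper variety has such a model, even after enlarging the ground field. Alterations are an adequate substitute once $p$ is inverted, but their degrees may be divisible by $p$. In this paper we use all formal models at once. The comparison isomorphisms pass to this limit without much effort. The difficulty is to show that the limit is still finite, and we prove that it is, in the almost sense, for every prime and in every dimension.

\subsection{Background}
Let $C$ be a complete algebraically closed extension of $\Q_p$, with valuation ring $\mO=\mO_C$, maximal ideal $\fm$ and residue field $k$. Choose $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\mO^\flat$. In $\Ainf=W(\mO^\flat)$ put $\mu=[\epsilon]-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $\txi=\varphi(\xi)$.

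Let $\fX$ be a smooth proper formal $\mO$-scheme. Bhatt, Morrow and Scholze proved that $R\Gamma_{\Ainf}(\fX)$ is a perfect complex, that its cohomology groups are Breuil--Kisin--Fargues modules, and that it specializes to crystalline, de Rham and \'etale cohomology. Yao \cite[Theorems 1 and 4]{Yao} gave a shorter route to the crystalline comparison and to the statement on cohomology groups. It uses the left Kan extension $A\mapsto A\Omega_A$ of the theory to arbitrary $\mO$-algebras.

The hypothesis of good reduction has been relaxed to semistable reduction in \cite{CK}, and to suitable log smooth models in \cite{KY,DDY}. For an arbitrary smooth proper rigid space there are theories with $p$ inverted, see \cite[\S13]{BMS} and \cite{Bosco}. There is also Zavyalov's theorem \cite{Zav} that the pro-\'etale nearby cycles of $\widehat\mO^+$ are almost coherent on any fixed model. That theorem does not control what happens as the model varies, because the functor $L\eta_\mu$ defining $A\Omega$ does not commute with direct images.

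For a quasi-compact quasi-separated smooth rigid space $X$ over $C$ we set
\[
R\Gamma_{\Ainf}(X):=\Big(\colim_{\fX}R\Gamma(\fX,A\Omega)\Big)^{\wedge}_{(p,\xi)},\qquad
R\Gamma_{\crys}(X/\Acris):=\Big(\colim_{\fX}\bL R\Gamma_{\crys}(\fX_{\mO/p}/\Acris)\Big)^{\wedge}_{p}.
\]
Here $\fX$ runs through the admissible formal models of $X$, and both theories on the right are left Kan extended from smooth algebras. These complexes are functorial in $X$ and carry a Frobenius.

\subsection{Main results}
Almost mathematics over $\Ainf$ refers to the elements $[\varpi]$ with $\varpi\in\fm^\flat$. A complex is \emph{almost perfect} if multiplication by each $[\varpi]$ factors through a perfect complex.

\begin{mainthm}\label{main:BKF}
Let $X$ be a smooth proper rigid space of dimension $d$ over $C$. Then $R\Gamma_{\Ainf}(X)$ is almost perfect and lies in degrees $[0,2d]$. Each $H=H^i_{\Ainf}(X)$ is an almost Breuil--Kisin--Fargues module, in the following sense.
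\begin{enumerate}[(1)]
\item $H$ is almost finitely presented over $\Ainf$.
\item There is a $\varphi$-equivariant map from $H$ to a finite free Breuil--Kisin--Fargues module which is an almost isomorphism after inverting $p$.
\item Frobenius induces an isomorphism $H[1/\xi]\isom H[1/\varphi(\xi)]$.
\end{enumerate}
\end{mainthm}

The next theorem says that this complex extends the one for good reduction and has the expected specializations. Let $\Omega^{j,+}\subset\Omega^j_X$ be the $\mO_X^+$-submodule generated by the forms $df_1\wedge\dots\wedge df_j$ with $f_i\in\mO_X^+$. It is a sheaf for the analytic topology, and $\Omega^{0,+}=\mO_X^+$.

\begin{mainthm}\label{main:comp}
Let $X$ be as in Theorem \ref{main:BKF}.
\begin{enumerate}[(1)]
\item If $X$ has a smooth model $\fX$, then $R\Gamma_{\Ainf}(\fX)\to R\Gamma_{\Ainf}(X)$ is an almost isomorphism.
\item There is a $\varphi$-equivariant isomorphism $R\Gamma_{\crys}(X/\Acris)\cong R\Gamma_{\Ainf}(X)\widehat\otimes^{\bL}\Acris$.
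\item $R\Gamma_{\Ainf}(X)/\xi\cong R\Gamma(X,\Omega^{\bullet,+})$. This complex has almost finitely presented cohomology and becomes $R\Gamma_{\dR}(X/C)$ after inverting $p$.
\item There are $\varphi$-equivariant isomorphisms
\begin{align*}
R\Gamma_{\Ainf}(X)[1/\mu]&\cong R\Gamma_{\ett}(X,\Z_p)\otimes\Ainf[1/\mu],\\
H^i_{\crys}(X/\Acris)[1/\mu]&\cong H^i_{\ett}(X,\Z_p)\otimes\Bcris .
\end{align*}
\end{enumerate}
\end{mainthm}

For an $\mO/p$-module $N$, let $h(N)$ be the supremum of the integers $r$ such that $(\mO/a)^r$ is a subquotient of $N$ whenever $|p|<|a|<1$.

\begin{maincor}\label{main:ineq}
For every smooth proper $X$ and every $i$,
\[
\dim_{\F_p}H^i_{\ett}(X,\F_p)\ \le\ h\big(H^i(X,\Omega^{\bullet,+}/p)\big)\ <\ \infty .
\]
If $X$ has a smooth model $\fX$, the middle term is at most $\dim_kH^i_{\dR}(\fX_k)$.
\end{maincor}

\begin{mainrmk}
The word ``almost'' cannot simply be erased from Theorem \ref{main:BKF}. For $X=\bP^1$, Chern classes of line bundles on the special fibres of larger and larger semistable models span an infinite-dimensional subspace of $H^2(R\Gamma_{\Ainf}(X)\otimes^{\bL}k)$, as one sees by taking degrees on components. The statement one would most like is that $R\Gamma_{\Ainf}(X)$ is almost isomorphic to a perfect complex. \emph{We do not prove this.} Our method leaves room for torsion such as $\bigoplus_n\mO/p^{1/p^n}$ in $H^i(X,\Omega^{j,+})$. Also, almost mathematics does not see the specialization to $W(k)$, and we make no finiteness claim about it.
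\end{mainrmk}

\subsection{Integral differential forms}
Through the Hodge--Tate comparison, Theorem \ref{main:BKF} rests on the following finiteness theorem.

\begin{mainthm}\label{main:finite}
Let $X$ be a smooth rigid space with a formal model that is proper over $\spf B$, where $B$ is an admissible $\mO$-algebra. Then $H^i(X,\Omega^{j,+})$ is an almost finitely presented $B$-module for all $i$ and $j$.
\end{mainthm}

This applies to proper $X$ with $B=\mO$, and to affinoid $X$ with $B=\mO^+(X)$. For $j=0$ it sharpens Bartenwerfer's theorem \cite{Bar1} that the higher cohomology of $\mO^+$ on a smooth affinoid is killed by a power of $p$. It follows from a local statement which takes the place of local uniformization.

\begin{mainthm}\label{main:local}
Let $U$ be a smooth affinoid, $x\in U$, $j\ge0$ and $\varpi\in\fm$. There is an open neighbourhood $U'\subset U$ of $x$ such that $\varpi$ kills the restriction map $H^a(U,\Omega^{j,+})\to H^a(U',\Omega^{j,+})$ for all $a>0$.
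\end{mainthm}

Each single class dies near $x$. The point is that one neighbourhood serves for all classes. By Temkin's altered local uniformization, all classes die on one finite \'etale cover of a neighbourhood. The trace of the function $1$ only shows that they are killed by the degree of the cover. We take instead the trace of a form of top degree, for which the trace is almost surjective however wild the cover is. Thus all classes are killed by a form $\eta$ of norm close to $1$.

We then cancel $\eta$ by contracting with vector fields. Contraction does not preserve the sheaves $\Omega^{j,+}$. It does act on their cohomology, because the vector fields can be integrated to a polydisc of radius close to $1$, and a polydisc is acyclic over any base. For $\mO^+$ this acyclicity goes back to Bartenwerfer \cite{Bar2}. For forms it is an analogue of the projective bundle formula for cdh-sheafified differentials of Elmanto and Morrow \cite{EM}.

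\subsection*{Conventions}
Rigid spaces are adic spaces, and their cohomology is taken in the analytic topology unless stated otherwise. Quotients and completions of complexes are derived. We write $\Omega^j_A=\Omega^j_{A/\mO}$, and $\widehat\Omega^j_A$ for its $p$-completion. Breuil--Kisin twists are trivialized using $\epsilon$. The closed unit disc is $\bD$.

A module $N$ over an $\mO$-algebra is almost finitely generated if, for each $\varpi\in\fm$, the submodule $\varpi N$ lies in a finitely generated submodule. It is almost finitely presented if multiplication by each $\varpi\in\fm$ factors through a finitely presented module. The same words apply over $\mO^\flat$ and $\Ainf$. A $(p,\xi)$-complete complex is almost zero as soon as its reduction modulo $(p,\xi)$ is. Its cohomology groups are then modules over $W(k)$, so they are killed by $\mu$.

We use that a spectral space of Krull dimension $n$ has cohomological dimension at most $n$ \cite{Scheiderer}.

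\section{$A\Omega$ for valuation rings}

\subsection{Cartier smoothness}
By \cite[Theorem 17.2]{BS}, $A\Omega_A$ is the derived prismatic cohomology of $A$ over the prism $(\Ainf,\txi)$. It depends only on the $p$-completion of $A$. Modulo $(p,\xi)$ it commutes with filtered colimits and derived tensor products. There is a natural Hodge--Tate map $\Omega^j_A\to H^j(A\Omega_A/\txi)$.

\begin{theorem}[Gabber--Ramero, Bouis]\label{thm:Cartier}
Let $V$ be a valuation ring that is faithfully flat over $\mO$, and let $A=V$ or $A=V[T^{\pm1}]$.
\begin{enumerate}[(1)]
\item $\bL_{A/\mO}=\Omega^1_A$ is a flat $A$-module, and $H^j(A\Omega_A/\txi)=\widehat\Omega^j_A$.
\item $A\Omega_A/\xi$ is the de Rham complex $\widehat\Omega^\bullet_A$.
\item Frobenius induces an isomorphism $A\Omega_A\isom L\eta_\xi\,\varphi_*A\Omega_A$.
\end{enumerate}
\end{theorem}

The assertion on the cotangent complex is in \cite[\S6.5]{GR}, and the rest of (1) is the Hodge--Tate comparison. Bouis \cite[\S\S2--3]{Bouis} proves that $V$ is $p$-Cartier smooth over $\mO$. Then so is $V[T^{\pm1}]$, and he shows that this property implies (2) and (3).

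\subsection{Passing to the perfection}
For an $\mO$-algebra $A$, let $S(A)$ be the spectral space of valuations on $A[1/p]$ which are at most $1$ on $A$ and make $p$ topologically nilpotent. It underlies the generic fibre of $\spf\widehat A$, which we may also regard as a diamond.

Put $K_n(A)=(\varphi^n_*A\Omega_A)/\txi$, and let $K(A)$ be the completed colimit along Frobenius. This is the perfectoidization of $A$, and it equals the arc cohomology of the structure sheaf \cite[Corollary 8.11]{BS}. Computing with a $v$-hypercover by perfectoid rings gives an almost isomorphism
\begin{equation}\label{eq:v}
K(A)\longrightarrow R\Gamma(S(A)_v,\widehat\mO^+).
\end{equation}
The same computation shows that $K(-)/p^n$ almost commutes with localization. Put $D^j(A)=\Omega^j_A\otimes_\mO C/\mO$ and $f=\zeta_p-1$. The Hodge--Tate map induces a natural map
\[
\alpha\colon D^j(A)\longrightarrow H^j(K(A)\otimes^{\bL} C/\mO).
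\]
For valuation rings, the next lemma is close to the computation of Galois cohomology in \cite{He}.

\begin{lemma}\label{lem:perf}
Let $A$ be as in Theorem \ref{thm:Cartier}. The image of $\alpha$ is $f\cdot H^j(K(A)\otimes^{\bL} C/\mO)$, and its kernel is almost equal to $D^j(A)[f^j]$. Hence $\alpha$ determines a natural exact sequence of almost modules
\[
H^j(K(A)\otimes^{\bL}\mO/f)\longrightarrow H^j(K(A)\otimes^{\bL} C/\mO)\longrightarrow D^j(A)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Write $N_n=\varphi^n_*A\Omega_A$, so that $N_n=L\eta_{\varphi^{-n}(\xi)}N_{n+1}$. The cohomology groups of $N_{n+1}/\varphi^{-n}(\xi)$ are the $\widehat\Omega^j_A$, on which $\txi$ acts as the nonzerodivisor $p$. Under this condition $L\eta$ commutes with reduction modulo $\txi$ \cite[Lemma 5.16]{Bhatt}. Iterating, we find
\[
K_0=L\eta_{f_n}K_n,\qquad f_n=(\zeta_p-1)/(\zeta_{p^{n+1}}-1),
\]
and $K_0\to K_n$ is the canonical map. Thus $H^j(K_n)/H^j(K_n)[f_n]\cong\widehat\Omega^j_A$, and the map from $H^j(K_0)$ to this quotient is multiplication by $f_n^j$. Since $\widehat\Omega^j_A$ is torsion free, the torsion of $H^*(K_n)$ is killed by $f_n$. Consider the exact sequence
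\[
0\to H^j(K_n)\otimes C/\mO\to H^j(K_n\otimes^{\bL} C/\mO)\to H^{j+1}(K_n)_{\mathrm{tors}}\to0 .
\]
It shows that the map from $D^j(A)$ to the middle term has kernel $D^j(A)[f_n^j]$ and cokernel killed by $f$. Pass to the colimit. As $D^j(A)$ is divisible and $|f_n|\to|f|$, this gives the first assertion.

For the second, multiplication by $f^j$ identifies $D^j(A)/D^j(A)[f^j]$ with $D^j(A)$. The $f$-torsion of $H^j(K\otimes^{\bL} C/\mO)$ is the image of $H^j(K\otimes^{\bL}\mO/f)$.
\end{proof}

\subsection{Sheaves of forms on spaces of valuations}
For $y\in S(A)$ let $V_y$ be the valuation ring in the residue field. The sheaf $\mO^+/p^n$ has stalks $V_y/p^n$. Let $\mD^j=\colim_n\Omega^j_{\mO^+/p^n}$, with transition maps given by multiplication by $p$. Its stalks are the modules $D^j(V_y)$. Put
\[
RD^j(A)=R\Gamma(S(A),\mD^j).
\]
The pair $(S(A),\mD^j)$ does not change if $A$ is replaced by its $p$-completion, or by its integral closure in $A[1/p]$. A filtered colimit of algebras gives a limit of spectral spaces, so $RD^j$ commutes with filtered colimits.

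\begin{lemma}\label{lem:formal}
Let $A\to A'$ be a map of $\mO$-algebras, inducing $\pi\colon S(A')\to S(A)$.
\begin{enumerate}[(1)]
\item The stalk of $R\pi_*\mD^j$ at $y$ is $RD^j(V_y\otimes_AA')$.
\item If $A$ is $p$-torsion free and its local rings are valuation rings, then $S(A)=\spec(A/p)$ and $RD^j(A)=D^j(A)$.
\item If $A\to A'$ is a filtered colimit of \'etale maps, then $RD^j(A')=RD^j(A)\otimes_AA'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the colimit over the rational neighbourhoods of $y$, and use that $\mO_y^+$ and $V_y$ have the same completion. In (2), a point is determined by its centre, and $\mD^j$ is the quasi-coherent sheaf attached to $D^j(A)$. In (3), part (2) applies to $V_y\otimes_AA'$. Therefore $R\pi_*\mD^j=\mD^j\otimes_AA'$. Cohomology commutes with this tensor product, because $A'$ is a filtered colimit of finite free $A$-modules.
\end{proof}

Now let $X$ be a smooth rigid space and $x\in X$. The composite
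\[
\Omega^j_{\mO^+_{X,x}}/p^n\twoheadrightarrow\Omega_x^{j,+}/p^n\longrightarrow\widehat\Omega^j_{V_x}/p^n
\]
is bijective, so both maps are. We obtain an exact sequence
\begin{equation}\label{eq:basic}
0\longrightarrow\Omega^{j,+}\longrightarrow\Omega_X^j\longrightarrow\mD^j\longrightarrow0 .
\end{equation}
Let $U$ be a smooth affinoid with admissible model $B$, so that $U=S(B)$. By Tate's acyclicity theorem, $H^1(U,\Omega^{j,+})$ is the cokernel of $\Omega^j(U)\to H^0RD^j(B)$, and $H^a(U,\Omega^{j,+})=H^{a-1}RD^j(B)$ for $a\ge2$. Lemma \ref{lem:formal}(3) now gives the following.

\begin{corollary}\label{cor:etale}
If $\spf B'\to\spf B$ is \'etale, with generic fibre $U'\to U$, then
\[
H^a(U',\Omega^{j,+})=H^a(U,\Omega^{j,+})\otimes_BB'\qquad(a>0).
\]
For the specialization map $\spe\colon X\to\fX$ to any model, $\spe_*\mD^j$ and the $R^a\spe_*\Omega^{j,+}$ with $a>0$ are quasi-coherent $p$-power torsion sheaves.
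\end{corollary}

\subsection{The K\"ahler seminorm}\label{ss:norm}
Let $F$ be the completed residue field at $x$, with its rank one absolute value $|\cdot|_x$ and valuation ring $\mO_F$. Localizing $V_x$ at the radical of $p$ gives a dense subring of $\mO_F$. Each element that is inverted divides every element of $\fm$. So this localization is an almost isomorphism on every $V_x$-module.

Put $\widehat\Omega^j_F=\widehat\Omega^j_{\mO_F}[1/p]$, normed by the lattice $\widehat\Omega^j_{\mO_F}$. The map $\Omega^1_{X,x}\otimes F\to\widehat\Omega^1_F$ has dense image and finite-dimensional source, so it is surjective. We write
\[
r=r(x)=\dim_F\widehat\Omega^1_F\le\dim X .
\]
A finite-dimensional normed $F$-space has bases that are arbitrarily close to orthonormal. Hence multiplication by any $\varpi\in\fm$ on $\widehat\Omega^1_{\mO_F}$ factors through $\mO_F^r$, and $\widehat\Omega^j_F$ is the normed exterior power of $\widehat\Omega^1_F$.

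The induced seminorm $\|\cdot\|_x$ on $\Omega^j_{X,x}$ is the K\"ahler seminorm studied in \cite{TemMet}. We put
\[
\Omega^{j,\circ}=\fm\,\Omega^{j,+}=\fm\otimes_\mO\Omega^{j,+}.
\]
This sheaf is almost isomorphic to $\Omega^{j,+}$, and its stalk at $x$ is $\{\eta:\|\eta\|_x<1\}$. On a quasi-compact quasi-separated space, a cohomology group of $\Omega^{j,\circ}$ vanishes if and only if that of $\Omega^{j,+}$ is almost zero.

\section{Discs, annuli and smooth models}

\subsection{The disc over an arbitrary base}

\begin{theorem}\label{thm:disc}
For every $\mO$-algebra $A$, the graded map $RD^*(A)\otimes_\mO\Omega^*_{\mO[s]}\to RD^*(A[s])$ is an almost isomorphism.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:formal}(1) we may assume that $A=V$ is a valuation ring in which $p$ is topologically nilpotent. By Lemma \ref{lem:formal}(3) we may localize $V$ so that it has rank one, and we may cover the affine line by two tori. So let $R=V[T^{\pm1}]$ and $S=S(R)$. We have to show that $D^j(R)\to R\Gamma(S,\mD^j)$ is an almost isomorphism. For the rest of the proof we work with almost modules.

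Let $N$ be $\mO/f$ or $C/\mO$. Let $\mH^j_N$ be the sheaf on $S$ associated with $U\mapsto H^j(K(\mO^+(U))\otimes^{\bL} N)$. Its stalk at $y$ is $H^j(K(V_y)\otimes^{\bL} N)$. The space $S$ has Krull dimension one. By \eqref{eq:v}, the Leray spectral sequence therefore reduces to exact sequences
\begin{equation}\label{eq:leray}
0\to H^1(S,\mH^{j-1}_N)\to H^j(K(R)\otimes^{\bL} N)\to H^0(S,\mH_N^j)\to0 .
\end{equation}

We claim that the middle term injects into the stalk at the Gauss point. That stalk is its localization at the polynomials $P\in V[T]$ which have a unit coefficient. The tower of $p$-power roots of $T$ identifies $K(\mO[T^{\pm1}])$, linearly over $\mO[T^{\pm1}]$, with the completion of
\[
\bigoplus_{b\in\Z[1/p]\cap[0,1)}\big(\mO\xrightarrow{\ \zeta^b-1\ }\mO\big)\otimes_\mO\mO[T^{\pm1}],
\]
where $\zeta^{m/p^n}=\zeta_{p^n}^m$. By the K\"unneth formula for $K$, the middle term of \eqref{eq:leray} has the form $N'\otimes_VR$ for a $V$-module $N'$. Each $P$ is a nonzerodivisor on such a module, since $R/P$ is flat over $V$. This proves the claim, and it follows that $H^1(S,\mH^j_N)=0$ for all $j$.

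By Lemma \ref{lem:perf} we have an exact sequence $\mH^j_{\mO/f}\to\mH^j_{C/\mO}\to\mD^j\to0$. Since $H^1(S,-)$ is right exact, it vanishes on $\mD^j$ and on the image of $\mH^j_{\mO/f}$. The second vanishing and \eqref{eq:leray} show that $H^j(K(R)\otimes^{\bL} C/\mO)$ surjects onto $H^0(S,\mD^j)$. By Lemma \ref{lem:perf} for $R$, this surjection factors through $D^j(R)$. Finally, $D^j(R)$ also has the form $N'\otimes_VR$, so it injects into the stalk at the Gauss point.
\end{proof}

\begin{corollary}\label{cor:disc}
Let $U$ be a smooth affinoid.
\begin{enumerate}[(1)]
\item For the projection $q\colon U\times\bD^r\to U$ we have $R^aq_*\Omega^{j,\circ}=0$ for $a>0$. If $\sum_{n,I}s^n\,ds_I\wedge\beta_{n,I}$ is the Taylor expansion of a section of $q_*\Omega^{j,\circ}$, then each $\beta_{n,I}$ is a section of $\Omega^{j-|I|,\circ}$.
\item If $U$ has a smooth model $\spf B$, then $\widehat\Omega^j_B\to R\Gamma(U,\Omega^{j,+})$ is an almost isomorphism.
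\item $\Omega^{j,+}(U)$ is bounded in the Banach space $\Omega^j(U)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By the theorem, the stalk of $Rq_*\mD^*$ at $x$ is almost $D^*(V_x)\otimes\Omega^*_{\mO[s_1,\dots,s_r]}$, placed in degree zero. The map to it from $q_*\Omega^*$ reduces the Taylor coefficients modulo $\Omega_x^{*,+}$, and it is surjective. Both assertions follow from \eqref{eq:basic}.

(2) The map is an isomorphism after tensoring with $C$. It is an almost isomorphism after tensoring with $C/\mO$, by the theorem, Lemma \ref{lem:formal}(3) and local \'etale coordinates.

(3) The ring $\mO^+(U)$ is an admissible model with reduced special fibre \cite[\S6.4]{BGR}. Let $U_0$ be the generic fibre of a dense smooth affine open of this model. The map $\mO(U)\to\mO(U_0)$ is an isometry and $\Omega^j(U)$ is finite projective. So boundedness can be tested on $U_0$, where it follows from (2).
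\end{proof}

\subsection{Acyclic affinoids}
Call a smooth affinoid $Z$ \emph{acyclic} if $H^a(Z,\Omega^{j,\circ})=0$ for all $a>0$ and all $j$.

\begin{proposition}\label{prop:acyclic}
Every point of a smooth affinoid $U$ lies in the image of an \'etale map $Z\to U$ with $Z$ acyclic.
\end{proposition}

\begin{proof}
Suppose that $Z$ is acyclic. Then so is $Z\times\bD$, by Theorem \ref{thm:disc} and \eqref{eq:basic}. So is the product of $Z$ with the unit circle, by Corollary \ref{cor:etale}. The standard cover of $\bP^1$ then shows that $H^a(Z\times\bP^1,\Omega^{j,\circ})=0$ for $a\ge2$. A closed annulus with radii in $|C^\times|$ is the intersection of two discs which cover $\bP^1$. By Mayer--Vietoris, its product with $Z$ is acyclic. Thus every product of discs and such annuli is acyclic.

By the main theorem of \cite{TemAlt}, $U$ has an \'etale cover by the generic fibre of a strictly semistable formal scheme. Zariski locally, the latter is affine and \'etale over some
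\[
B_0=\mO\langle T_0,\dots,T_n\rangle/(T_0\cdots T_m-c),\qquad c\ne0 .
\]
The generic fibre of $\spf B_0$ is covered by products of discs and annuli. This is clear if $c$ is a unit. Otherwise the valuations $v_0,\dots,v_m$ of $T_0,\dots,T_m$ range over a compact simplex. At each point of it some $v_i$ is positive, and the point has a neighbourhood in the simplex which is a box in the other coordinates.

If $Y$ is one of these products, its preimage has an affine model that is \'etale over $\mO^+(Y)$. This preimage is acyclic by Corollary \ref{cor:etale}.
\end{proof}

\section{Uniform local vanishing}

In this section $U$ is a smooth affinoid and $x\in U$ is a point of any rank. The field $F$ and the integer $r$ are as in Subsection \ref{ss:norm}.

\subsection{Traces}

\begin{lemma}\label{lem:trace}
Let $F'/F$ be a finite extension. Then $\widehat\Omega^j_{F'}=F'\otimes_F\widehat\Omega^j_F$. The operator norm of $\Tr\colon\widehat\Omega^j_{F'}\to\widehat\Omega^j_F$ is at most $1$ for all $j$, and equals $1$ for $j=r$.
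\end{lemma}

\begin{proof}
Write $V=\mO_F$ and $V'=\mO_{F'}$. By \cite[Theorem 6.3.23]{GR}, $\bL_{V'/V}=\Omega^1_{V'/V}$, and the zeroth almost Fitting ideal of this module is the different $\mathfrak d$. Completing the transitivity triangle gives an exact sequence
\[
0\to V'\otimes_V\widehat\Omega^1_V\to\widehat\Omega^1_{V'}\to\Omega^1_{V'/V}\to0 .
\]
This proves the first assertion, and shows that $\widehat\Omega^r_{V'}$ is almost equal to $\mathfrak d^{-1}\otimes_V\widehat\Omega^r_V$. The trace pairing almost identifies $\mathfrak d^{-1}$ with $\operatorname{Hom}_V(V',V)$, and turns $\Tr$ into evaluation at $1$. There are $F$-linear retractions $F'\to F$ of norm arbitrarily close to $1$. So $\Tr(\mathfrak d^{-1})$ is almost equal to $V$, which settles the case $j=r$.

For $j<r$, the norm of $\Tr\eta$ is the supremum of $\|\Tr(\eta)\wedge\beta\|$ over $\beta\in\widehat\Omega_F^{r-j}$ with $\|\beta\|\le1$. Since $\Tr(\eta)\wedge\beta=\Tr(\eta\wedge\beta)$, it is at most $\|\eta\|$.
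\end{proof}

Let $\pi\colon Y\to U$ be finite \'etale, and let $V'_x$ be the integral closure of $V_x$ in the algebra of the fibre at $x$. Its local rings are valuation rings. By Lemma \ref{lem:formal}, the stalk of $R\pi_*\mD^j$ at $x$ is $D^j(V'_x)$, which is a quotient of the stalk of $\pi_*\Omega^j$. Hence $R^a\pi_*\Omega^{j,\circ}=0$ for $a>0$. By Lemma \ref{lem:trace}, the usual trace sends $\pi_*\Omega^{j,\circ}$ into $\Omega^{j,\circ}$. We obtain maps $\Tr\colon H^a(Y,\Omega^{j,\circ})\to H^a(U,\Omega^{j,\circ})$ satisfying
\begin{equation}\label{eq:proj}
\Tr(\eta'\wedge\pi^*e)=\Tr(\eta')\wedge e\qquad\text{for }\eta'\in\Omega^{*,\circ}(Y),\ e\in H^a(U,\Omega^{*,\circ}).
\end{equation}

\begin{proposition}\label{prop:top}
Let $0<\lambda<1$. There are an affinoid neighbourhood $U_1$ of $x$ and a form $\eta\in\Omega^{r,\circ}(U_1)$ with $\|\eta\|_x>\lambda$ such that $\eta\wedge e|_{U_1}=0$ for every $e\in H^a(U,\Omega^{j,\circ})$ with $a>0$.
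\end{proposition}

\begin{proof}
Choose $Z\to U$ as in Proposition \ref{prop:acyclic}. An \'etale map is locally an open immersion followed by a finite \'etale map \cite[Lemma 2.2.8]{Huber}. Taking a Galois closure, we find a finite Galois cover $\pi\colon Y\to U_1$ of an affinoid neighbourhood of $x$, and a quasi-compact open $W\subset Y$ which meets $\pi^{-1}(x)$ and maps to $Z$ over $U$. Every class $e$ vanishes on every Galois translate of $W$.

These translates cover the preimage of the set of generizations of $x$. That preimage is $S(V'_x)=\spec(V'_x/p)$. So there are $h_1,\dots,h_m\in V_x'$ such that the sets $\{|h_i|=1\}$ cover it and each lies in a translate of $W$. After shrinking $U_1$, the $h_i$ lift to $\mO^+(Y)$. By compactness of the constructible topology, we may shrink further so that the same two properties hold on all of $Y$. The sets $\{|h_i|=1\}$ come from a Zariski cover of the affine model $\spf\mO^+(Y)$. Corollary \ref{cor:etale} now gives $\pi^*e=0$ for all $e$.

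The stalk $(\pi_*\Omega^r)_x$ has dense image in the sum of the $\widehat\Omega^r_{F'}$, where $F'$ runs through the factors of the algebra of the fibre over $F$. By Lemma \ref{lem:trace}, after shrinking $U_1$ once more there is $\eta'\in\Omega^{r,\circ}(Y)$ with $\|\Tr\eta'\|_x>\lambda$. Take $\eta=\Tr\eta'$ and apply \eqref{eq:proj}.
\end{proof}

\subsection{Integrating vector fields}
We write $s=(s_1,\dots,s_r)$.

\begin{lemma}\label{lem:flow}
Let $V=\mO_F$, let $\partial_1,\dots,\partial_r\colon V\to V$ be $\mO$-linear derivations, and let $0\neq\varpi\in\fm$. There is a map of $\mO$-algebras $\tau\colon V\to V\langle s\rangle$ such that, for all $v\in V$,
\[
\tau(v)\equiv v+\varpi\sum_i\partial_i(v)s_i\pmod{(s)^2},\qquad\tau(v)-v\in\fm V\langle s\rangle .
\]
\end{lemma}

\begin{proof}
For $c\in\mO$ let $m_c$ be the substitution $s\mapsto cs$. Suppose that $\tau_n\colon V\to V[s]/(s)^n$ lifts the identity. The obstruction to lifting it modulo $(s)^{n+1}$ lies in $\operatorname{Ext}^1_V(\bL_{V/\mO},J)$, where $J=(s)^n/(s)^{n+1}$. As $J$ is $p$-complete, this group is $\operatorname{Ext}^1_V(\widehat\Omega^1_V,J)$. It is killed by $\fm$, by Subsection \ref{ss:norm}. Replacing $\tau_n$ by $m_c\tau_n$ multiplies the obstruction by $c^n$. So $m_c\tau_n$ lifts for every $c\in\fm$.

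Choose $c_2,c_3,\ldots\in\fm$ with $\prod_n|c_n|>|\varpi|^{1/2}$. Start from $\tau_2(v)=v+\sum\partial_i(v)s_i$, and let $\tau_{n+1}$ lift $m_{c_n}\tau_n$. Put $b_n=\varpi/(c_2\cdots c_{n-1})$. The maps $m_{b_n}\tau_n$ are compatible and define $\tau\colon V\to V[\![s]\!]$. Its coefficients of degree $\ell$ have absolute value at most $|\varpi|^{\ell/2}$, so $\tau$ has the required properties.
\end{proof}

For a form $\beta=\sum s^n\,ds_I\wedge\beta_{n,I}$ on a relative polydisc, put $\iota_I(\beta)=\beta_{0,I}$. Write $[r]=\{1,\dots,r\}$.

\begin{lemma}\label{lem:spread}
Let $\eta\in\Omega^r(U)$ and $0<\lambda<\|\eta\|_x$. There are an affinoid neighbourhood $U'$ of $x$ and a morphism $\sigma\colon U'\times\bD^r\to U$, equal to the inclusion on $U'\times\{0\}$, such that the function $g=\iota_{[r]}(\sigma^*\eta)$ satisfies $|g|_x>\lambda$.
\end{lemma}

\begin{proof}
Linear forms of norm at most $1$ on $\widehat\Omega^1_F$ are derivations of $\mO_F$. Choose such $\partial_i$, and $\varpi\in\fm$, with
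\[
|\varpi^r\langle\eta,\partial_1\wedge\dots\wedge\partial_r\rangle|_x>\lambda .
\]
Let $\tau$ be given by Lemma \ref{lem:flow}. Since $\fm\mO_F\subset\widehat V_x$, it sends $\widehat V_x$ into $\widehat V_x\langle s\rangle$. It remains to spread $\tau$ out.

After shrinking $U$ we may write $\mO(U)=C\langle t,y\rangle/(G)$, where $t$ is a system of \'etale coordinates, the equations $G$ have coefficients in $\mO$, and the square matrix $\partial G/\partial y$ is invertible over $\mO(U)$. For large $N$, Newton's lemma says the following over any $p$-complete flat $\mO$-algebra: if $G(t',y')\equiv0$ modulo $p^{2N}$, there is a unique $y''\equiv y'$ modulo $p^N$ with $G(t',y'')=0$.

We have $\mO^+_{U,x}/p^{2N}=\widehat V_x/p^{2N}$. So on some affinoid neighbourhood $U'$ there are tuples $t',y'$ in $\mO^+(U')[s]$, with constant terms $t,y$, whose images at $x$ are congruent to $\tau(t),\tau(y)$ modulo $p^{2N}$. After shrinking $U'$ we have $G(t',y')\equiv0$ modulo $p^{2N}$. The solution $(t',y'')$ in $\mO^+(U')\langle s\rangle$ defines $\sigma$. By uniqueness, $\sigma$ is the inclusion at $s=0$.

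The value of $g$ at $x$ is a fixed polynomial in the linear coefficients of $t'$. It tends to $\varpi^r\langle\eta,\partial_1\wedge\dots\wedge\partial_r\rangle$ as $N\to\infty$, so any large $N$ will do.
\end{proof}

\subsection{Contraction}

\begin{proof}[Proof of Theorem \ref{main:local}]
Since $\fm=\fm^2$, we may replace $\Omega^{j,+}$ by $\Omega^{j,\circ}$, and it is enough to find a neighbourhood on which $\varpi^2$ kills the restriction map. We may assume $\varpi\ne0$. We use induction on $j$, for all $U$ at once. There is nothing to prove for $j<0$.

Take $U_1$ and $\eta$ from Proposition \ref{prop:top}, with $\lambda=|\varpi|$. Then take $\sigma\colon U_2\times\bD^r\to U_1$ and $g$ from Lemma \ref{lem:spread}, with the same $\lambda$. As $|g|_x>|\varpi|$, we may assume that $\varpi/g\in\mO^+(U_2)$. By Corollary \ref{cor:disc}(1), the operators $\iota_I$ induce maps
\[
\iota_I\colon H^a(U_2\times\bD^r,\Omega^{\ell,\circ})=H^a(U_2,q_*\Omega^{\ell,\circ})\longrightarrow H^a(U_2,\Omega^{\ell-|I|,\circ}),
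\]
and $\iota_\emptyset$ is restriction to the zero section.

Let $e\in H^a(U,\Omega^{j,\circ})$ with $a>0$. We apply $\iota_{[r]}\sigma^*$ to the relation $\eta\wedge e=0$. The identity $\iota_{[r]}(\beta\wedge\gamma)=\sum_I\pm\,\iota_{[r]\setminus I}(\beta)\wedge\iota_I(\gamma)$ holds at the level of sheaves, and gives
\[
g\cdot e|_{U_2}=\sum_{\emptyset\ne I\subset[r]}\pm\,\iota_{[r]\setminus I}(\sigma^*\eta)\wedge\iota_I(\sigma^*e).
\]
The classes $\iota_I(\sigma^*e)$ on the right lie in groups $H^a(U_2,\Omega^{j',\circ})$ with $j'<j$. By induction there is a neighbourhood $U_3\subset U_2$ such that $\varpi$ kills the restriction of all these groups to $U_3$. Then $\varpi g\cdot e|_{U_3}=0$, and so $\varpi^2e|_{U_3}=0$. None of the choices depended on $e$.
\end{proof}

\section{Finiteness of integral Hodge cohomology}

We use two facts about an admissible $\mO$-algebra $B$. First, $B$ is almost noetherian: every submodule of an almost finitely generated module is almost finitely presented. This is due to Kiehl, see \cite[\S2.11]{Zav}, and it holds for $\mO^\flat$ as well. In particular the almost finitely generated modules form a Serre subcategory. Second, admissible formal schemes have coherent structure sheaves, and a coherent sheaf on a proper one over $\spf B$ has finitely generated cohomology \cite[Chapter I]{FK}.

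\begin{lemma}\label{lem:row0}
Let $X$ be smooth, and let $\fX$ be a model that is proper over $\spf B$. Then $H^b(\fX,\spe_*\Omega^{j,+})$ is almost finitely generated over $B$.
\end{lemma}

\begin{proof}
Put $\mG=\spe_*\Omega^{j,+}$, and let $\mF\subset\mG$ be the image of $\Omega^j_{\fX}$. The sheaf $\mF$ is of finite type and $p$-torsion free, hence coherent. By Corollary \ref{cor:disc}(3), $\mG\subset p^{-N}\mF$ for some $N$. The sheaf
\[
\mG/\mF=\ker\big(p^{-N}\mF/\mF\to\spe_*\mD^j\big)
\]
is quasi-coherent by Corollary \ref{cor:etale}. It is therefore the union of its coherent subsheaves. On affine opens it is almost finitely generated. So for every $\varpi\in\fm$ there is a coherent sheaf $\mF'$ with $\varpi\mG\subset\mF'\subset\mG$, and the lemma follows.
\end{proof}

The argument below compares a sequence of spectral sequences, as in the proof of finiteness in \cite[\S5]{Scholze}.

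\begin{proof}[Proof of Theorem \ref{main:finite}]
Fix $j$ and $\varpi\in\fm$. Every model $\fX$ that is proper over $B$ gives a spectral sequence
\[
E_2^{b,a}(\fX)=H^b(\fX,R^a\spe_*\Omega^{j,+})\Longrightarrow H^{a+b}(X,\Omega^{j,+}).
\]
We claim that there is an admissible blow-up $\pi\colon\fX'\to\fX$ such that $\varpi$ kills $E_2^{b,a}(\fX)\to E_2^{b,a}(\fX')$ whenever $a>0$.

Cover $\fX$ by finitely many affine opens, with generic fibres $U_m$. By Theorem \ref{main:local}, each $U_m$ has a finite cover by quasi-compact opens $U_{mn}$ such that $\varpi$ kills the restriction maps on higher cohomology. Choose $\fX'$ so that every $U_{mn}$ comes from an open subset of $\fX'$. By Corollary \ref{cor:etale}, the sheaf $R^a\spe_*\Omega^{j,+}$ on $\fX$ is generated over the $m$-th affine open by $H^a(U_m,\Omega^{j,+})$. Hence $\varpi$ kills the map $\pi^{-1}R^a\spe_*\Omega^{j,+}\to R^a\spe'_*\Omega^{j,+}$. This proves the claim.

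Now pass to the quotient of the category of $B$-modules by the almost finitely generated modules. The row $a=0$ vanishes there, by Lemma \ref{lem:row0}. So $\varpi$ kills the whole map of $E_\infty$-pages. On $H=H^i(X,\Omega^{j,+})$ this says that $\varpi\,\mathrm{Fil}^b_{\fX}H\subset\mathrm{Fil}^{b+1}_{\fX'}H$ in the quotient category. After $i+1$ successive blow-ups we find that $\varpi^{i+1}H$ is almost finitely generated. Since $\varpi$ was arbitrary, so is $H$. It is then almost finitely presented.
\end{proof}

\section{The comparison theorems and the individual cohomology groups}

From now on $X$ is smooth and proper of dimension $d$. We write
\[
M=R\Gamma_{\Ainf}(X),\qquad E=R\Gamma_{\ett}(X,\Z_p)\otimes\Ainf,\qquad \xi_n=\mu/\varphi^{-n}(\mu).
\]

\subsection{The specializations}\label{ss:spec}
The space $X$ is the limit of its models. Hence $M/(p^m,\xi^m)$ is the cohomology of a complex of sheaves on $X$ with stalks $A\Omega_{V_x}/(p^m,\xi^m)$. By Theorem \ref{thm:Cartier}(1), the corresponding complex modulo $(p,\txi)$ has cohomology sheaves $\Omega^{j,+}/p$ for $0\le j\le d$. In particular $A\Omega_{V_x}$ lies in degrees $[0,d]$, and $M$ lies in degrees $[0,2d]$.

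\begin{lemma}\label{lem:isogeny}
The cone of $M\to\varphi_*M$ is killed by a power of $\xi$. Let $M_\infty$ be the completed colimit of the $\varphi_*^nM$. There are $\varphi$-equivariant maps
\[
M\longrightarrow M_\infty\longrightarrow R\Gamma(X_v,\mathbb A_{\mathrm{inf}})\longleftarrow E
\]
whose cones are killed by a power of $\mu$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:Cartier}(3) gives $A\Omega_{V_x}=L\eta_{\xi_n}\varphi^n_*A\Omega_{V_x}$. By \cite[Lemma 6.9]{BMS}, the cohomology of the cone of $A\Omega_{V_x}\to\varphi_*^nA\Omega_{V_x}$ is killed by $\xi_n^{2d}$, which divides $\mu^{2d}$. We reduce modulo $(p^m,\xi^m)$, take cohomology on $X$, either set $n=1$ or take the colimit over $n$, and take the limit over $m$. These steps keep the complexes bounded, and multiply the exponent by a constant depending only on $d$. This treats $M\to\varphi_*M$ and $M\to M_\infty$.

The second map is an almost isomorphism by \eqref{eq:v}. The third is an almost isomorphism by the primitive comparison theorem \cite[Theorem 5.7]{BMS}. Their cones therefore have cohomology killed by $\mu$.
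\end{proof}

\begin{proof}[Proof of Theorem \ref{main:comp}]
Part (1) can be checked modulo $(p,\txi)$, where it follows from Corollary \ref{cor:disc}(2).

For (2), left Kan extend the crystalline comparison for smooth algebras \cite[Theorem 12.1]{BMS}, \cite[Theorem 5.2]{BS}, and take the completed colimit over the models.

By Theorem \ref{thm:Cartier}(2), $M/\xi$ is the $p$-completion of $R\Gamma(X,\Omega^{\bullet,+})$. The latter has almost finitely presented cohomology by Theorem \ref{main:finite}. Such an $\mO$-module has bounded torsion, and its torsion free quotient is a bounded submodule of a finite-dimensional $C$-vector space. It is thus already $p$-complete, which proves (3).

Part (4) follows from Lemma \ref{lem:isogeny} and (2), since $\Bcris=\Acris[1/\mu]$.
\end{proof}

\begin{lemma}\label{lem:modp}
The $\mO^\flat$-modules $H^i(M/p)$ are almost finitely generated.
\end{lemma}

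\begin{proof}
Put $N=H^i(M/p)$. The module $N/\xi N$ embeds in $H^i(X,\Omega^{\bullet,+}/p)$, so it is almost finitely generated. Let $\varpi\in\fm^\flat$ with $|\varpi|>|\xi|$, and choose a finitely generated $N_0\subset N$ with $\varpi N\subset N_0+\xi N$. The module $Q=\varpi(N/N_0)$ is derived $\xi$-complete and satisfies $Q=(\xi/\varpi)Q$. So $Q=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:ineq}]
Let $b=\dim H^i_{\ett}(X,\F_p)$. By Theorem \ref{main:comp}(4), the torsion free quotient $L$ of $H^i(M/p)$ has rank $b$. By Lemma \ref{lem:modp}, for each nonzero $\varpi\in\fm^\flat$ there is a free module of rank $b$ between $\varpi L$ and $L$. For $|\varpi|>|\xi|$ it follows that $(\mO^\flat/(\xi/\varpi))^b$ is a subquotient of $L/\xi$, and hence of $N=H^i(X,\Omega^{\bullet,+}/p)$. So $b\le h(N)$.

If $\varpi N$ lies in a submodule with $m$ generators for some $\varpi\in\mO$ with $|\varpi|>|p|$, then $h(N)\le m$ by the theory of elementary divisors. This proves that $h(N)$ is finite. If $\fX$ is a smooth model, then $N$ is almost isomorphic to $H^i_{\dR}(\fX_{\mO/p})$. That module has $\dim_kH^i_{\dR}(\fX_k)$ generators, because a perfect complex over $\mO$ is a sum of shifts of cyclic modules.
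\end{proof}

\subsection{Breuil--Kisin--Fargues modules}
It remains to pass from $M/p$ to $M$. For $m\ge0$ put $\mO_m=\Ainf/\varphi^{-m}(\xi)$, which we identify with $\mO$ through $\varphi^m$. Let $B_m$ be the $\varphi^{-m}(\xi)$-adic completion of $\Ainf[1/p]$. It is a discrete valuation ring with uniformizer $\mu$, and $B_0=\Bdrp$.

Call an $\Ainf$-module \emph{negligible} if for each $\varpi\in\fm^\flat$ it is killed by $p^c[\varpi]$ for some $c$. Such modules form a Serre subcategory. The image of $[\varpi]$ in $\mO_m$ has absolute value $|\varpi|^{p^m}$. Consequently, given $\varpi$ and a constant $c_1$, there is a $c$ such that
\begin{equation}\label{eq:growth}
p^{c_1(m+1)}\ \text{ divides }\ p^c[\varpi]\ \text{ in }\mO_m\text{, for all }m.
\end{equation}

\begin{lemma}\label{lem:points}
The group $H^i(M\otimes^{\bL}\mO_m)$ has rank $b_i=\dim H^i_{\ett}(X,\Q_p)$, and the map
\[
H^i(M/\mu)\longrightarrow\prod_{m\ge0}\big(H^i(M\otimes^{\bL}\mO_m)[1/p]\big)
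\]
has negligible kernel.
\end{lemma}

\begin{proof}
For $m=0$ the group has bounded torsion, by Theorem \ref{main:comp}(3). Its rank is $\dim H^i_{\dR}(X/C)$, which equals $b_i$ by \cite[Theorem 13.1]{BMS}. By Lemma \ref{lem:isogeny}, the cone of $M\to\varphi^m_*M$ is killed by $\xi_m^{c_0}$, with $c_0$ independent of $m$. Moreover $\xi_m=p^m$ in $\mO_m$. So $H^i(M\otimes^{\bL}\mO_m)$ has rank $b_i$, and its torsion is killed by $p^{c_1(m+1)}$ for a constant $c_1$. By \eqref{eq:growth}, the product of these torsion submodules is negligible. It now suffices to show that the cones of the two maps
\[
M/\mu\longrightarrow R\lim_nM/\xi_n\longrightarrow\prod_mM\otimes^{\bL}\mO_m
\]
have negligible cohomology.

The fibre of the first map is a limit of complexes $M/\varphi^{-n}(\mu)$. Modulo $p$, any given $\varpi\in\fm^\flat$ kills all but finitely many of them. So this fibre is almost zero.

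For the second map, let $\Gamma_n$ be the cokernel of the injection $\Ainf/\xi_n\to\prod_{m<n}\mO_m$. The element $\mu/\varphi^{-m}(\xi)$ maps to $p^m(\zeta_p-1)$ in $\mO_m$, and to zero in the other factors. By \eqref{eq:growth}, $\Gamma_n$ is killed by $p^c[\varpi]$ with $c$ independent of $n$. The cone is $R\lim_nM\otimes^{\bL}\Gamma_n$, so its cohomology is killed by $(p^c[\varpi])^2$.
\end{proof}

\begin{proposition}\label{prop:lattice}
There are a finite free Breuil--Kisin--Fargues module $P$ and a $\varphi$-equivariant map $u\colon H^i(M)\to P$ with negligible kernel and cokernel.
\end{proposition}

\begin{proof}
Put $H=H^i(M)$ and $T=H^i_{\ett}(X,\Z_p)/\text{torsion}$. The complex
\[
R\lim_n\big(M/\varphi^{-m}(\xi)^n\big)[1/p]
\]
is complete over $B_m$, and its reduction $(M\otimes^{\bL}\mO_m)[1/p]$ is perfect. So it is perfect over $B_m$. Its special and generic fibres both have Betti numbers $b_*$, by Lemmas \ref{lem:points} and \ref{lem:isogeny}. Its cohomology is therefore free. In degree $i$ we get a lattice $\Xi_m\subset T\otimes B_m[1/\mu]$ with
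\[
\Xi_m/\mu=H^i(M\otimes^{\bL}\mO_m)[1/p].
\]
As $\xi_m$ is a unit in $B_m$, the map $1\otimes\varphi^m$ identifies $\Xi_m$ with $\Xi_0$. Since $H/\mu H\subset H^i(M/\mu)$, Lemma \ref{lem:points} shows that
\[
\Lambda=\ker\Big(H/\mu H\to\prod_m\Xi_m/\mu\Big)
\]
is negligible.

By Fargues's theorem \cite[Theorem 4.28, Lemma 4.26]{BMS}, there is a finite free Breuil--Kisin--Fargues module $P$ with $P[1/\mu]=T\otimes\Ainf[1/\mu]$ and $P\otimes B_0=\Xi_0$. Its Frobenius gives $P\otimes B_m=\Xi_m$ for all $m$. We have $\bigcap_n\xi_n\Ainf=\mu\Ainf$ by \cite[Lemma 3.23]{BMS}. Hence an element of $P[1/\mu]$ lies in $P$ as soon as it lies in every $\Xi_m$. The \'etale comparison thus restricts to a map $u\colon H\to P$.

Let $H_0$ be the $\mu$-power torsion of $H$. It is killed by a power of $\mu$, by Lemma \ref{lem:isogeny}. The quotient $\ker(u)/H_0$ is killed by the exponent of the torsion of $H^i_{\ett}(X,\Z_p)$. Now $H_0/\mu H_0$ injects into $H/\mu H$, and $H_0$ maps to zero in each $\Xi_m$. So $H_0/\mu H_0\subset\Lambda$. It follows that $H_0$, and then $\ker(u)$, is negligible.

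The cokernel of $u$ is also killed by a power of $\mu$, so it is enough to treat its $\mu$-torsion. Suppose that $\mu y=u(h)$ with $y\in P$. Then the class of $h$ lies in $\Lambda$. If $p^c[\varpi]$ kills $\Lambda$, we can write $p^c[\varpi]h=\mu h'$, and then $p^c[\varpi]y=u(h')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:BKF}]
The range of degrees was noted in Subsection \ref{ss:spec}. Part (3) follows from Lemma \ref{lem:isogeny}, and part (2) from Proposition \ref{prop:lattice}.

A complex is almost perfect exactly when every $[\varpi]$ acts on it by zero in the Verdier quotient of $D(\Ainf)$ by the perfect complexes. So the almost perfect complexes form a thick subcategory $\mathcal P$. It contains all almost finitely generated $\mO^\flat$-modules, because a finitely presented $\mO^\flat$-module is perfect over $\Ainf$.

Let $H=H^i(M)$. By Lemma \ref{lem:modp}, $H/pH$ and $H[p]$ belong to $\mathcal P$. Hence $p$ acts invertibly on $H$ in $D(\Ainf)/\mathcal P$. If $p^c[\varpi]$ kills the kernel and cokernel of $u$, then multiplication by $(p^c[\varpi])^2$ on $H$ factors through $P$. Therefore $[\varpi]^2$ acts on $H$ by zero in $D(\Ainf)/\mathcal P$, which means that it factors through an object of $\mathcal P$. Then $[\varpi]^3$ factors through a perfect complex. As $\varpi$ was arbitrary, every $H^i(M)$ is almost perfect, and so is $M$.

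Finally, write $H$ as a filtered colimit of finitely presented modules. Any map from a perfect complex to $H$ factors through one of them. So multiplication by each $[\varpi]$ on $H$ factors through a finitely presented module. This proves (1).
\end{proof}

\end{document}
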